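\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
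\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fib}{fib}

\title[Categorified quantum $\gl_n$ over the sphere]
{Categorified quantum $\gl_n$ and its 2-representations over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Khovanov--Lauda--Rouquier 2-category of $\gl_n$, in the form with $n$ families of bubbles, is defined over the sphere spectrum. It is the homotopy 2-category of a graded $(\infty,2)$-category in which every spectrum of 2-morphisms is a wedge of spheres. The 2-representations given by cyclotomic KLR algebras lift in the same sense, together with a homotopy coherent action. This supplies a spectral categorified quantum group of the kind sought by Dranowski, Guo, Lauda and Manion. The main step is a graded lift of type $A$ Soergel bimodules. Monodromic sheaves of spectra give a lift once the polynomial variables are inverted, and a degree bound in the derived Drinfeld center removes every obstruction to extending it.
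\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Khovanov homology and the arc algebras behind it can be defined over the sphere spectrum $\Sph$ \cite{LS,LLS}. In these refinements the free abelian group in each quantum degree is replaced by a wedge of copies of $\Sph$, and identities between structure maps are replaced by coherent homotopies.

Link homologies are governed by categorified quantum groups, and Dranowski, Guo, Lauda and Manion \cite{DGLM} proposed that higher representation theory should admit a refinement of the same kind. As evidence, they constructed an action of the 2-category $\cU_Q(\gl_n)$ on the spectral arc algebras, up to homotopy and modulo $2$. They observed that a coherent theory would need a version of $\cU_Q(\gl_n)$ with spectra of 2-morphisms \cite[\S1.3, \S1.5]{DGLM}. In this paper we construct such an object and its highest weight 2-representations.

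\subsection{A spectral categorified quantum group}

Let $\cU(\gl_n)$ be the Khovanov--Lauda--Rouquier 2-category \cite{KL,Rou} over $\Z$, in the form used by Webster \cite{Web1}. It has one family of bubbles for each of the $n$ coordinates of a weight. It contains the 2-category $\cU_Q(\gl_n)$ of \cite{DGLM}, which has $n-1$ families; see Definition~\ref{def:U}.

\begin{maintheorem}\label{thm:A}
For every $n$ there is a graded additive $(\infty,2)$-category $\mathbf U(\gl_n)$ with
\[
\mathbf U(\gl_n)\otimes_{\Sph}\Z\simeq\cU(\gl_n).
\]
Its homotopy 2-category is $\cU(\gl_n)$, and in each quantum degree the spectrum of 2-morphisms between two 1-morphisms is a finite wedge of copies of $\Sph$.
\end{maintheorem}

There is no ring map $\Z\to\Sph$, so such a lift cannot be produced by extension of scalars. The Burnside category method of \cite{LLS} does not apply either, since it needs nonnegative structure constants.

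\subsection{Spectral 2-representations}

For a dominant weight $\lambda$, let $\cV(\lambda)$ be the 2-representation of $\cU(\gl_n)$ on projective modules over cyclotomic KLR algebras. It categorifies the irreducible representation with highest weight $\lambda$.

\begin{maintheorem}\label{thm:B}
For every dominant $\lambda$ there is a 2-representation $\mathbf V(\lambda)$ of $\mathbf U(\gl_n)$ with $\mathbf V(\lambda)\otimes_{\Sph}\Z\simeq\cV(\lambda)$ as 2-representations. In particular, every cyclotomic KLR algebra of type $A$ lifts to a graded ring spectrum that is a finite wedge of spheres.
\end{maintheorem}

Here a 2-representation is a module in the $\infty$-categorical sense, so the action is integral and fully coherent. The weights $\lambda=(2,\dots,2,0,\dots,0)$ are those related to arc algebras \cite{BS}, and they underlie the action studied in \cite{DGLM}.

\subsection{Soergel bimodules}

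We deduce both theorems from a statement about finitely many variables.

\begin{maintheorem}\label{thm:C}
For every $N$, the graded 2-category of singular Soergel bimodules over $\Z[x_1,\dots,x_N]$ lifts to an $(\infty,2)$-category whose spectra of 2-morphisms are, in each degree, finite wedges of copies of $\Sph$.
\end{maintheorem}

The 2-morphisms being lifted are the bimodule maps themselves, with no higher Ext groups.

The proof has two parts. After the $x_a$ are inverted, Soergel bimodules become monodromic sheaves on $GL_N(\mathbb C)$, by theorems of Taylor \cite{Tay} and Eberhardt--Eteve \cite{EE}. Sheaves make sense with spectral coefficients, and this gives a lift over the torus. We then extend this lift across the hyperplanes $x_a=0$.

The obstructions to doing so lie in the derived Drinfeld center. If one remembers a separate grading for each block of each parabolic subgroup, the obstructions away from the origin cancel. What remains is a local cohomology group at the origin. We show that it lives in negative degrees, so it cannot obstruct a graded lift. The same degree estimate produces the 2-representations.

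\subsection{Further remarks}

\begin{remark}
Kitchloo \cite{Kit} and Liu \cite{Liu} study spectral Soergel bimodules built from Bott--Samelson spaces. There the quantum degree is the dimension of a cell. In our lifts, as in \cite{LLS}, it is an independent grading and all cells have dimension zero. Coherent structures on Soergel bimodules in characteristic zero are developed in \cite{LMRSW}.

Our reduction to identity 1-morphisms is the annular evaluation of Queffelec--Rose \cite{QR}, which also appears in Webster's fullness theorem \cite{Web1}. Section~\ref{sec:center} is close in spirit to the computation of derived traces by Gorsky--Hogancamp--Wedrich \cite{GHW}.
\end{remark}

\begin{remark}
Some questions remain open. The $n$th family of bubbles is used in the proof, and we do not lift the smaller 2-category $\cU_Q(\gl_n)$ itself, although it maps to the homotopy 2-category of $\mathbf U(\gl_n)$. We make no claim of uniqueness. We do not compare $\mathbf V(2,\dots,2,0,\dots,0)$ with the ring spectra of \cite{LLS}, and we treat only type $A$.
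\end{remark}

\subsection{Outline}

Section~\ref{sec:prelim} sets up the obstruction theory and recalls the algebra. Section~\ref{sec:center} proves the degree estimate. Section~\ref{sec:torus} constructs the lift over the torus, and Section~\ref{sec:extend} extends it, proving Theorem~\ref{thm:C}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:reps}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lifts}

Let $\Gamma$ be a finitely generated free abelian group. A \emph{$\Gamma$-graded category} is an idempotent complete additive $\infty$-category with an action $X\mapsto X\{\gamma\}$ of the symmetric monoidal groupoid $\Gamma$. We write $\Hom(X,Y)$ for the graded mapping spectrum, whose degree $\gamma$ part consists of maps $X\{\gamma\}\to Y$. Unless qualified, ``degree'' refers to $\Gamma$. Base change along a homomorphism $\Gamma\to\Gamma'$ is called \emph{regrading}.

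Monoidal categories are algebras in graded categories, and 2-categories are categories enriched in them. A 2-category with finitely many objects is identified with the monoidal category formed by the sum of its morphism categories. We write $D(\cA)$ for the stable category of additive presheaves of spectra on $\cA$. It is compactly generated by $\cA$.

\begin{definition}
Let $\cC$ be an ordinary graded category, monoidal category or 2-category whose mapping groups are free abelian. Let $\Bbbk$ be a connective $E_\infty$-ring with $\pi_0\Bbbk=\Z$. A \emph{lift} of $\cC$ to $\Bbbk$ is a $\Bbbk$-linear object $\cA$ of the same kind with an equivalence $\cA\otimes_\Bbbk\Z\simeq\cC$. Lifts form a space $\Lift_\cC(\Bbbk)$. If $\Bbbk$ is not mentioned, it is $\Sph$.
\end{definition}

A bounded below spectrum whose homology is free and concentrated in homological degree zero is a wedge of copies of $\Sph$. So $\cA$ is a lift of $\cC$ exactly when its homotopy category is $\cC$ and its mapping spectra are such wedges.

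\begin{lemma}\label{lem:cohesive}
For $m\geq1$ and $A$ an abelian group, $\Lift_\cC$ preserves the pullbacks
\[
\tau_{\le m}\Sph\simeq\tau_{\le m-1}\Sph\times_{\Z\oplus(\pi_m\Sph)[m+1]}\Z,
\qquad
\Z\oplus A[m]\simeq\Z\times_{\Z\oplus A[m+1]}\Z .
\]
Moreover $\Lift_\cC(\Sph)\simeq\lim_m\Lift_\cC(\tau_{\le m}\Sph)$.
\end{lemma}

\begin{proof}
The corresponding statements hold for connective modules \cite[\S16.2, \S19.2]{SAG}, and we apply them to mapping spectra. All the categories in a compatible family of lifts have the same homotopy category. Hence the limit of the family is a lift, and taking this limit is inverse to base change.
\end{proof}

We call a monoidal category $\cC'$ a \emph{restriction} of $\cC$ if it is obtained in two steps. First pass to a full subcategory closed under products, whose unit is a summand of $\one$. Then invert a homogeneous $f\in\End(\one)$ that satisfies $f\otimes X=X\otimes f$ on this subcategory.

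Both steps can be performed on a lift $\cA$. For the second, take the Verdier quotient by the ideal generated by the cone of $f$. This inverts $f$ on mapping spectra, because $X\otimes\operatorname{cone}f\simeq\operatorname{cone}f\otimes X$. We obtain a lift $\cA'$ of $\cC'$ for which $D(\cA')$ is a full subcategory of $D(\cA)$ closed under products. Since they come from inclusions of full subcategories, the maps $\Lift_\cC\to\Lift_{\cC'}$ are functorial in the poset of restrictions.

\subsection{Centers and obstructions}

Let $\cC$ be an ordinary monoidal category as above and put $D=D(\cC)$. The \emph{center} $\cZ(D)$ is the category of graded, $\Z$-linear, colimit preserving $D$-bimodule endofunctors of $D$. Evaluation at $\one$ is a conservative functor $M\mapsto M^\flat$ to $D$.

Suppose $\cC$ is linear over a graded commutative ring $\Lambda$, with flat mapping groups. A graded $\Lambda$-module $K$ gives the object $K\otimes_\Lambda\one$ of $\cZ(D)$. Put
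\[
\Def(\cC;K)=\Hom_{\cZ(D)}(\one,K\otimes_\Lambda\one),\qquad
\Def(\cC)=\Def(\cC;\Lambda),
\]
\[
T(\cC)=\fib\bigl(\Def(\cC)_0\to\End(\one)_0\bigr).
\]
The complex $\Def(\cC;K)$ consists of bimodule natural transformations. So it maps to $\Def(\cC';K)$ for every restriction $\cC'$.

\begin{lemma}\label{lem:tangent}
For $A$ finite and $m\ge1$, we have $\Lift_\cC(\Z\oplus A[m])\simeq\Omega^\infty(T(\cC)\otimes A[m+3])$, compatibly with restriction.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cohesive} the left side is $\Omega^3\Lift_\cC(\Z\oplus A[m+3])$, based at the trivial lift. For a presentable monoidal category $E$, the monoidal automorphisms of $\mathrm{id}_E$ form the fiber of the map $\cZ(E)^\times\to E^\times$ on invertible objects \cite[\S5.3.2]{HA}. So the third loop space at $E$ of the space of monoidal categories is the fiber of $\Aut_{\cZ(E)}(\one)\to\Aut_E(\one)$.

Take $E=D\otimes(\Z\oplus A[m+3])$. In these two groups, the automorphisms that reduce to the identity over $\Z$ form $\Omega^\infty(\Def(\cC)_0\otimes A[m+3])$ and $\Omega^\infty(\End(\one)_0\otimes A[m+3])$.
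\end{proof}

\begin{lemma}\label{lem:criterion}
Let $(\cC_J)$ be a finite poset of restrictions of $\cC$. Suppose the fiber $T'$ of $T(\cC)\to\lim T(\cC_J)$ has no cohomology above cohomological degree $2$. Then $\Lift_\cC(\Sph)\to\lim\Lift_{\cC_J}(\Sph)$ is surjective on $\pi_0$.
\end{lemma}

\begin{proof}
Fix a point of the target and lift it along the Postnikov tower of $\Sph$. By Lemmas~\ref{lem:cohesive} and~\ref{lem:tangent}, the ways to pass from $\tau_{\le m-1}\Sph$ to $\tau_{\le m}\Sph$ are the paths between two points of $\Omega^\infty(T'\otimes(\pi_m\Sph)[m+4])$. This space is connected.
\end{proof}

Now assume that $\cC$ is rigid. The multiplication $\operatorname{mult}\colon D\otimes D\to D$ then has a colimit preserving right adjoint. This adjoint is a bimodule functor and sends $\one$ to the coend $\int^{a\in\cC}a\boxtimes a^\vee$. The functor $(-)^\flat$ is precomposition with $\operatorname{mult}$, so precomposition with the right adjoint is its left adjoint $\Ind$. Thus
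\begin{equation}\label{eq:coend}
\Ind(x)^\flat\simeq\int^{a\in\cC}a\,x\,a^\vee .
\end{equation}
The objects $\Ind(x)$ for $x\in\cC$ are compact generators of $\cZ(D)$.

\begin{lemma}\label{lem:morita}
Let $\cC$ be rigid and let $\epsilon$ be a summand of $\one$. Suppose $\one$ is a summand of a finite sum of objects $a\epsilon b$. Then restriction $\cZ(D)\to\cZ(\epsilon D\epsilon)$ is an equivalence.
\end{lemma}

\begin{proof}
The functor $M\mapsto\epsilon M^\flat$ is conservative, since $M^\flat a\epsilon b\simeq a(\epsilon M^\flat)b$. It preserves colimits and has left adjoint $\Ind$. For $x\in\epsilon D\epsilon$, only the objects $a\in\epsilon\cC\epsilon$ contribute to $\epsilon\Ind(x)^\flat$ in \eqref{eq:coend}. So both centers are monadic over $\epsilon D\epsilon$, with the same monad.
\end{proof}

\begin{lemma}\label{lem:etale}
If $\Lambda\to\Lambda'$ is a graded \'etale map and $K$ is a $\Lambda'$-module, then $\Def(\cC;K)\simeq\Def(\cC\otimes_\Lambda\Lambda';K)$.
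\end{lemma}

\begin{proof}
Put $D'=D\otimes_\Lambda\Lambda'$. By adjunction, $\Def(\cC;K)$ consists of transformations from $\operatorname{mult}$ to $K\otimes_{\Lambda'}\operatorname{mult}$, viewed as $D'$-bimodule functors
\[
D'\otimes_DD'=D\otimes_\Lambda(\Lambda'\otimes_\Lambda\Lambda')\longrightarrow D'.
\]
Since $\Lambda'$ is a direct factor of $\Lambda'\otimes_\Lambda\Lambda'$, the functor $\operatorname{mult}$ is the projection to a direct factor of this bimodule.
\end{proof}

\subsection{Soergel bimodules}

Let $R=\Z[x_1,\dots,x_N]$ with $\deg x_a=1$. Our degree is half the usual quantum degree, and $R\{d\}$ is generated in degree $d$.

Fix an integer $n'\geq N$, which may be enlarged at will. A weight $\mu\in\Z_{\ge0}^{n'}$ with sum $N$ cuts the variables into blocks. Let $W_\mu\subset S_N$ be the subgroup preserving the blocks and $R^\mu$ its ring of invariants. Put $\ell_\mu=\sum_i\binom{\mu_i}2$.

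\begin{definition}
The 2-category $\cS_N$ of \emph{singular Soergel bimodules} has these weights as objects. Its 1-morphisms are generated, under tensor products, sums, shifts and summands, by the rings $R^\mu$ viewed as $(R^\mu,R^\nu)$- or $(R^\nu,R^\mu)$-bimodules whenever $R^\nu\subset R^\mu$. Its 2-morphisms are bimodule maps. The monoidal category $\cH_N$ is generated in the same way by $B_s=R\otimes_{R^s}R$, for the simple reflections $s$.
\end{definition}

We use the following standard facts, which hold over $\Z$.
\begin{enumerate}
\item[(S1)] The bimodule $B_\mu=R\otimes_{R^\mu}R$ is a summand of a product of unshifted $B_s$'s \cite{El}. Hence $\cH_N$ is the endomorphism category of $(1^N,0,\dots,0)$. Its mapping groups are finitely generated free $R$-modules \cite{EW,Abe}.
\item[(S2)] We have $R\cong\bigoplus_{w\in W_\mu}R^\mu\{\ell(w)\}$ over $R^\mu$, and each inclusion $R^\nu\subset R^\mu$ is a Frobenius extension with trace of degree $\ell_\mu-\ell_\nu$. So every 1-morphism has left and right adjoints, which agree up to shift. In particular $B_\mu^\vee=B_\mu\{-\ell_\mu\}$.
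\item[(S3)] Let $\Delta_s=[B_s\to R]$ and $\nabla_s=[R\{1\}\to B_s]$, with $B_s$ in homological degree zero. Products along reduced words give well defined invertible objects $\Delta_w,\nabla_w$ of $D(\cH_N)$, and $\nabla_sB_s\simeq B_s\simeq B_s\nabla_s$. The $\nabla_w$ generate $D(\cH_N)$ and are semiorthogonal for the Bruhat order. The complex $\Hom(\Delta_v,\nabla_w)$ is $R$ for $v=w$ and zero otherwise. See \cite[\S\S5--6]{ARV}, together with \cite{Abe} for the passage from diagrams to bimodules.
\end{enumerate}

\subsection{The categorified quantum group}

\begin{definition}[cf.\ Section 2.1 of \cite{Web1}]\label{def:U}
Let $\cU_Q(\gl_n)$ be as in \cite[\S4.4]{DGLM}, with objects $\mu\in\Z^n$ and generating 1-morphisms $E_i,F_i$ for $1\le i<n$. The 2-category $\cU=\cU(\gl_n)$ is obtained by adjoining bubbles of color $n$ and taking the idempotent completion.

Explicitly, we adjoin to each $\End(\one_\mu)$ the coefficients of a series $c(u)=1+\sum_{r\geq1}c_ru^r$, with $\deg c_r=r$. This series slides freely across strands of color less than $n-1$. It is multiplied by $1-xu$, where $x$ is the dot, when it crosses a strand of color $n-1$ in the direction that increases $\mu_n$.
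\end{definition}

The 2-category $\cU$ is graded by $\frac12\Z$, and we regrade $\cS_N$ when comparing the two. Adding $(1,\dots,1)$ to all weights is an automorphism of $\cU$. We write $\nu>\mu$ if $\nu-\mu$ is a nonempty sum of positive roots, and $\|\mu\|$ for the Euclidean norm. A \emph{word} is a composite of the $E_i$ and $F_i$. We use three facts.

\begin{enumerate}
\item[(U1)] The mapping groups between words are spanned, over the bubbles, by dotted diagrams with no closed components and no superfluous crossings \cite[\S3.2]{KL}. So they are finitely generated in each degree, and $\End(\one_\mu)$ is a quotient of the polynomial ring $\Pi$ on the bubbles of positive degree. For a word $x\colon\mu\to\mu$ of length $L$, the group $\Hom(\one_\mu,x)$ vanishes below degree $-C_L(1+\|\mu\|)$, with $C_L$ independent of $\mu$.
\item[(U2)] For $n\le n'$ there is a 2-functor $\Phi\colon\cU\to\cS_N$ \cite[\S6]{KL}, \cite{Web1}. It pads with zeros the nonnegative weights of sum $N$, and kills all other weights. (Its formulas are integral, and the relations may be checked over $\mathbb Q$.) Put $p_i=\prod(1-x_au)$, the product taken over the $i$th block. Then $c(u)$ goes to $p_n$ and, up to signs, the bubbles of color $i<n$ go to the coefficients of $(p_i/p_{i+1})^{\pm1}$. So $\Pi\to R^\mu$ is surjective, and bijective in degrees at most $\min_{i\le n}\mu_i$.
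\item[(U3)] For $n=n'$, every 1-morphism of $\cS_N$ is a summand of a sum of shifts of words. Indeed, merging two blocks, splitting a block and moving an empty block are all given by divided powers.
\end{enumerate}

\begin{lemma}[cf.\ \cite{QR}]\label{lem:reduction}
Let $x\colon\mu\to\mu$ be a word of length $L>0$. Then $x$ is a summand of $ab\oplus y$, where $y$ is a sum of shifts of shorter words, $ab$ is a word of length $L$, and $b\colon\mu\to\nu$ is a word in the $E_i$ with $\nu>\mu$.
\end{lemma}

\begin{proof}
Move all the $E_i$ to the right. We have $E_iF_j\cong F_jE_i$ for $i\neq j$, and $E_iF_i$ is a summand of the sum of $F_iE_i$ and shifts of the identity.
\end{proof}

\section{Degrees in the center}\label{sec:center}

In this section $\cZ=\cZ(D(\cS_N))$. By (S2) and Lemma~\ref{lem:morita}, this is also the center of $D(\cH_N)$. For $M\in\cZ$ and a 1-morphism $x\colon\mu\to\mu$, put
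\[
M\la x\ra=\Hom(\one_\mu,xM^\flat)\{\ell_\mu\},\qquad M\la\mu\ra=M\la\one_\mu\ra .
\]
The shift is chosen so that (S2) and centrality give
\begin{equation}\label{eq:rotate}
M\la ab\ra\simeq M\la ba\ra .
\end{equation}
Let $P_\mu$ be the shift of $\Ind(\one_\mu)$ that corepresents $M\mapsto M\la\mu\ra$. Call a set $I$ of objects \emph{upper} if it contains every object greater than one of its members.

\begin{lemma}\label{lem:generate}
Let $I$ be upper and suppose $M\la\mu\ra=0$ for all $\mu\in I$. Then $M\la x\ra=0$ for every $x$ that factors through a member of $I$. If $I$ contains all objects, then $M=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:rotate} and (U3) we may assume that $x$ is a word from $\mu$ to $\mu$, with $\mu\in I$. Use descending induction on $\mu$, and then induction on the length. In Lemma~\ref{lem:reduction} we have $M\la ab\ra\simeq M\la ba\ra$, and $ba$ is an endomorphism of $\nu>\mu$.
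\end{proof}

\begin{lemma}\label{lem:positive}
For all $\mu$ and $\nu$, the complex $P_\mu\la\nu\ra$ is concentrated in degrees $\geq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:rotate} and (S2),
\[
M\la B_\nu\ra\simeq\bigoplus_{w\in W_\nu}M\la\nu\ra\{\ell(w)\}.
\]
The object $\Ind(B_\mu)$ corepresents $M\la B_\mu^\vee\ra\simeq\bigoplus_{w\in W_\mu}M\la\mu\ra\{-\ell(w)\}$, so it has $P_\mu$ as a summand. By (S1), it is therefore enough to show that $\Hom(\one,b'\Ind(b)^\flat)$ lies in degrees $\ge0$ when $b$ and $b'$ are products of $B_s$'s. We compute this in $D(\cH_N)$.

By (S3), the identity functor has a finite filtration with quotients $X\mapsto\nabla_w\otimes_R\Hom(\Delta_w,X)$. Substituting it into \eqref{eq:coend} filters $\Ind(b)^\flat$ by the objects
\[
(\nabla_w\,b\,\Delta_w^\vee)\otimes_{R\otimes R}R .
\]
By the Koszul resolution of $R$, each of these is an iterated extension of objects $\nabla_wb\Delta_w^\vee\{i\}[i]$ with $i\ge0$. It remains to show that $\Hom(\Delta_w,b'\nabla_wb)$ lies in degrees $\geq0$.

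If $vs>v$, there is a triangle $\nabla_v\{1\}\to\nabla_vB_s\to\nabla_{vs}$, and $\nabla_{vs}B_s\simeq\nabla_vB_s$. The same holds on the left. So $b'\nabla_wb$ is an iterated extension of objects $\nabla_v\{d\}$ with $d\geq0$, and (S3) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:approx}
Let $I$ be a nonempty upper set and $c=\min_{\mu\in I}\ell_\mu$. There is a triangle $M\to\one\to Q$ in $\cZ$ with the following properties.
\begin{enumerate}
\item $M$ lies in the localizing subcategory generated by the $P_\mu\{d\}$ with $\mu\in I$ and $d\ge c$.
\item $M\la\nu\ra$ lies in degrees $\geq c$ for every $\nu$.
\item $Q\la\mu\ra=0$ for every $\mu\in I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M\to\one$ be the colocalization with respect to the compact objects listed in (1). Then (2) follows from Lemma~\ref{lem:positive}. Let $\mu\in I$. The complex $Q\la\mu\ra$ vanishes in degrees $\geq c$ by construction. It vanishes in degrees $<c$ because $M\la\mu\ra$ and $\one\la\mu\ra=R^\mu\{\ell_\mu\}$ both do.
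\end{proof}

\begin{corollary}\label{cor:vanish}
Let $N\geq1$, let $\Lambda=R^{S_N}$, and let $K=H^N_{\mathfrak m}(\Lambda)$ be its local cohomology at the ideal of elements of positive degree. Let $\cC'$ be a rigid $\Gamma'$-graded monoidal category with free mapping groups. Then $\Def(\cH_N\otimes\cC';K)$ vanishes in degree $0\in\Z\times\Gamma'$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:approx} to the set of all objects. Then $Q=0$ by Lemma~\ref{lem:generate}, so $\one$ lies in the localizing subcategory generated by the $P_\mu\{d\}$ with $d\geq0$.

On the other hand, $R^\mu$ is a polynomial ring with generators of degrees $1,\dots,\mu_i$ for each $i$. So $(K\otimes_\Lambda\one)\la\mu\ra=H^N_{\mathfrak m}(R^\mu)\{\ell_\mu\}$ lies in degrees at most
\[
\sum_i\binom{\mu_i}2-\sum_i\binom{\mu_i+1}2=-N<0 .
\]

By Lemma~\ref{lem:morita} we may replace $\cH_N\otimes\cC'$ by $\cS_N\otimes\cC'$. The unit of its center is built by colimits from the objects $P_\mu\{d\}\boxtimes\Ind(x')$, with $d\geq0$ and $x'\in\cC'$. The degree zero maps from such an object to $K\otimes_\Lambda\one$ form the complex $(K\otimes_\Lambda\one)\la\mu\ra_d\otimes\Hom(x',\one)_0$, which is zero.
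\end{proof}

\section{A lift over the torus}\label{sec:torus}

\subsection{Multigraded systems}

Let $J\subset\{0,\dots,N-1\}$. Cut $\{1,\dots,N\}$ into blocks after each positive element of $J$. Let $W_J$ be the corresponding Young subgroup and $\Gamma_J$ the free abelian group on the blocks. Give $x_a$ the degree of its block, and put
\[
j(J)=\min(J\cup\{N\}),\qquad R_J=R[x_a^{-1}:a>j(J)].
\]
Let $\cC_J$ be the monoidal category of $\Gamma_J$-graded $R_J$-bimodules generated by the localized $B_s$ with $s\in W_J$. Thus $\cC_\varnothing=\cH_N$, and all the variables are inverted when $0\in J$.

For $I\subset J$, let $\cC_J^I$ be the regrading of $\cC_J$ along $\Gamma_J\to\Gamma_I$. It is a restriction of $\cC_I$. The categories $D(\cC_J)$ therefore form a diagram, contravariant in $J$, of graded categories and product preserving functors.

\begin{definition}
Let $\mathfrak F$ be a family of subsets $J$ that is closed under enlargement. A \emph{system} on $\mathfrak F$ is a lift of this diagram over $\mathfrak F$. In other words, it consists of lifts $\cA_J$ of $\cC_J$ for $J\in\mathfrak F$, with coherent identifications, for $I\subset J$, of the regrading of $\cA_J$ with the restriction of $\cA_I$.
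\end{definition}

\begin{proposition}\label{prop:torus}
There is a system on the family of subsets that contain $0$.
\end{proposition}

The rest of this section proves the proposition, and all subsets are assumed to contain $0$.

\subsection{Monodromic sheaves}

Let $G_J\subset GL_N(\mathbb C)$ be the block upper triangular subgroup, and let $B$ be the Borel subgroup. Put
\[
\widetilde G_J=\{(g,z)\in G_J\times\mathbb C^{\mathrm{blocks}}:\det g_b=e^{2\pi iz_b}\text{ for each block }b\}.
\]
This is a central extension of $G_J$ by $\Gamma_J$. Adding the coordinates $z_b$ gives homomorphisms $\widetilde G_J\to\widetilde G_I$ for $I\subset J$.

Sheaves of spectra, with the functors $f_!$, form a symmetric monoidal functor on locally compact Hausdorff spaces \cite{Vol}. So convolution makes the sheaves on $\widetilde G_J$ into a $\Gamma_J$-graded monoidal category, functorially in $J$. Regrading along $\Gamma_J\to\Gamma_I$ replaces $\widetilde G_J$ by the preimage of $G_J$ in $\widetilde G_I$, which is a closed subgroup. Forgetting the grading replaces it by $G_J$.

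Let $\mathbf D_J$ be the full subcategory of sheaves that are locally constant over each Bruhat cell. This condition says that the sheaf is locally constant along left and right translations by $B$. It is therefore preserved by convolution and by the functors above.

For $w\in W_J$, let $\delta_w\in\mathbf D_J$ be the $!$-pushforward of the dualizing sheaf of the universal cover of $BwB$. It is well defined up to a grading shift. These covers are contractible, which has three consequences:
\begin{itemize}
\item $\delta_e$ is a unit for $\mathbf D_J$;
\item $\delta_v\delta_w\simeq\delta_{vw}$, up to a grading shift, when the lengths add;
\item $\Hom(\delta_w,-)$ is a costalk along the cell.
\end{itemize}
The Bruhat stratification is a Whitney stratification with links of finite type. Hence the $\delta_w$ are compact generators, and the mapping spectra between them are bounded below. By exodromy \cite[\S A.9]{HA}, $\mathbf D_J\otimes\Z$ is the corresponding category of sheaves with integer coefficients. That category is known.

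\begin{theorem}[Eberhardt--Eteve \cite{EE}; see also Taylor \cite{Tay}]\label{thm:EE}
Forget the gradings. The compact objects of $\mathbf D_{\{0\}}\otimes\Z$ are monoidally equivalent to bounded complexes in $\cC_{\{0\}}$. The equivalence is linear over $\End(\delta_e)=\Z[\pi_1B]=R_{\{0\}}$, and it sends $\delta_s$ to the cone of the multiplication map $B_s\to\one$.
\end{theorem}

In \cite{EE} the sheaves live on the double quotient by the unipotent radical of $B$. That group is contractible, so pullback followed by an even homological shift identifies their monoidal category with ours.

\subsection{Proof of Proposition~\ref{prop:torus}}

We will use the following observation. In a torsion free graded module over a graded domain, if $rf$ is nonzero and homogeneous, then so is $f$. In particular, any generator of a free graded module of rank one is homogeneous.

Let $s=(i\ \ i+1)$ and $\alpha=x_i-x_{i+1}$, and work on the minimal parabolic subgroup of $s$. By Theorem~\ref{thm:EE}, the bounded below spectrum $\Hom(\delta_e,\delta_s)$ has homology $R_{\{0\}}/(\alpha)$, concentrated in homological degree zero. The generator is homogeneous and lifts to $\pi_0$ by the Hurewicz theorem. Shift $\delta_s$ so that the lift has degree zero, and put
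\[
\mathbf B_s=\fib(\delta_e\to\delta_s).
\]
Under Theorem~\ref{thm:EE}, the map $\mathbf B_s\to\delta_e$ reduces to $B_s\to\one$.

Let $\cA_J\subset\mathbf D_J$ be generated by the images of the $\mathbf B_s$, $s\in W_J$, under products, sums, shifts and summands. Its mapping spectra are bounded below, with free homology in homological degree zero, so they are wedges of spheres. It generates $\mathbf D_J$, so $\mathbf D_J=D(\cA_J)$.

Theorem~\ref{thm:EE} identifies $\cA_J\otimes\Z$ with $\cC_J$ as ungraded monoidal categories, compatibly for all $J$. It remains to check that the geometric $\Gamma_J$-grading on maps between products of $B_s$'s is the standard one. The two gradings agree on $\End(\one)$, for the appropriate sign of the action of $\Gamma_J$, and they agree on $B_s\to\one$. The generator $\eta$ of $\Hom(\one,B_s)$ is homogeneous for both. It has the same degree in both, since its composite with $B_s\to\one$ is $\alpha$.

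Invert the roots of $W_J$. These two maps then split $B_s=\one\oplus Q_s$ by an idempotent of degree zero for both gradings. Let $\underline s,\underline t$ be words in the simple reflections. The module $\Hom(Q_{\underline s},Q_{\underline t})$ is free of rank one if the words have the same product in $W_J$, and is zero otherwise. In the first case the two gradings on it differ by a constant $\kappa(\underline s,\underline t)\in\Gamma_J$.

This constant is additive under composition and tensor product, so it defines a central extension of $W_J$ by $\Gamma_J$. The extension splits over $\Gamma_J\otimes\mathbb Q$ because $W_J$ is finite. Hence $\kappa(\underline s,\underline t)=\sigma(\underline s)-\sigma(\underline t)$ for an additive function $\sigma$ of words.

The adjunction unit $\one\to B_sB_s$ is homogeneous for the standard grading and has two components. One lies in $Q_sQ_s$. The other is $(\eta\otimes\eta)/\alpha$, which is not defined over $R_J$. If $\sigma(s)\neq0$, these components would have different geometric degrees. Each would then belong to the geometrically graded submodule $\Hom(\one,B_sB_s)$, a contradiction. So $\sigma=0$, and the gradings agree after inverting the roots. They therefore agree, by (S1). \qed

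\section{Extension across the coordinate hyperplanes}\label{sec:extend}

\begin{proposition}\label{prop:cube}
Suppose $0\notin I$. The cube $J\mapsto\Def(\cC^I_J)_0$, indexed by the subsets $J\supset I$, is cartesian.
\end{proposition}

\begin{proof}
Put $k=j(I)\geq1$. It is enough to fix $J\cap\{k,\dots,N-1\}$ and treat the cube in the directions $0,\dots,k-1$.

Let $\Lambda=\Z[e_1,\dots,e_k]$ be the ring of symmetric polynomials in $x_1,\dots,x_k$. Each $\cC_J^I$ is linear over $\Lambda$, with flat mapping groups. For a graded $\Lambda$-module $K$, let $\tau(K)$ be the total fiber of the cube $\Def(\cC_J^I;K)_0$. This is an exact functor of $K$, and we must show that $\tau(\Lambda)=0$.

Define $K^0=\Lambda$ and $K^{r+1}=K^r[e_{k-r}^{-1}]/K^r$. Then $K^k=H^k_{\mathfrak m}(\Lambda)$. It is enough to show that $\tau$ vanishes on $K^k$ and on $K^r[e_{k-r}^{-1}]$ for $0\le r<k$.

Every element of $K^r$ or $K^r[e_{k-r}^{-1}]$ is killed by a power of the ideal
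\[
\mathfrak a_r=(e_k,\dots,e_{k-r+1}).
\]
This ideal is generated by the last $r$ coefficients of $\prod_{a\le k}(u-x_a)$. Over $R_J$, this polynomial is the product of the monic polynomial
\[
p(u)=\prod_{a\le j(J)}(u-x_a)
\]
and a polynomial with invertible constant term. So $\mathfrak a_r$ generates the unit ideal of $R_J$ when $j(J)<r$. For these coefficient modules, the vertices with $j(J)<r$ therefore vanish.

\emph{The module $K^k$.} Only the initial vertex remains. The category there has the form $\cH_k\otimes\cC'$, and the vertex vanishes by Corollary~\ref{cor:vanish}.

\emph{The module $K=K^r[e_{k-r}^{-1}]$.} We show that each edge $J\to J'=J\cup\{r\}$, with $r\notin J$, is an equivalence. If $j(J)<r$, both ends vanish. So assume that $j=j(J)>r$. Put
\[
C=R_J^{W_J},\qquad C'=R_{J'}^{W_{J'}},\qquad
C''=C'\Bigl[\,\prod_{a\le r<b\le j}(x_a-x_b)^{-1}\Bigr].
\]
The $C$-algebra $C'$ classifies monic factorizations $p=p_1p_2$ with $\deg p_1=r$ and $p_2(0)$ invertible. Its localization $C''$ classifies those in which $p_1$ and $p_2$ are coprime, so $C''$ is \'etale over $C$.

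Over $(C/\mathfrak a_r)[e_{k-r}^{-1}]$ we have $p=u^rq$ with $q(0)$ invertible. The only factorization is then $p_1=u^r$, $p_2=q$, and it is coprime. So $C$, $C'$ and $C''$ agree modulo $\mathfrak a_r$ once $e_{k-r}$ is inverted. By \'etaleness they also agree modulo every power of $\mathfrak a_r$. Hence
\[
K\otimes_\Lambda C=K\otimes_\Lambda C'=K\otimes_\Lambda C'' .
\]
By Lemma~\ref{lem:etale}, our edge is the map on $\Def(-;K\otimes_\Lambda C'')$ that compares $\cC_J^I\otimes_CC''$ with $\cC_{J'}^I\otimes_{C'}C''$. We identify the second category with a corner of the first.

The ring $R_J\otimes_CC''$ is a product of factors indexed by the $r$-element subsets $S\subset\{1,\dots,j\}$, which record the roots of $p_1$. Let $\epsilon$ be the summand of the unit given by $S=\{1,\dots,r\}$. On a factor with $sS=S$, the bimodule $B_s$ keeps its usual form. Between the factors $S$ and $sS\neq S$, it is the graph of $s$, which is invertible.

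Composing such graphs gives, for each $S$, the graph $g_S$ of the shuffle that takes $\{1,\dots,r\}$ to $S$. The summand of the unit indexed by $S$ is $g_S\epsilon g_S^{-1}$. Conjugation by the $g_S$ takes the summands of $B_s$ to $\epsilon$ or to bimodules $B_t$ with $t\in W_{J'}$ simple, and every such $B_t$ occurs. Thus
\[
\epsilon\,(\cC_J^I\otimes_CC'')\,\epsilon=\cC_{J'}^I\otimes_{C'}C'' ,
\]
and the edge is restriction to this corner. It is an equivalence by Lemma~\ref{lem:morita}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Start with the system of Proposition~\ref{prop:torus}. We extend it to all subsets, one at a time. Let $I$ be a maximal subset on which it is not yet defined, so that $0\notin I$. By regrading, the system determines a point of the target of
\[
\Lift_{\cC_I}(\Sph)\longrightarrow\lim_{J\supsetneq I}\Lift_{\cC_J^I}(\Sph).
\]
An extension of the system to $I$ is a preimage of this point.

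By Proposition~\ref{prop:cube}, the complex $T'$ of Lemma~\ref{lem:criterion} is the desuspension of the total fiber of the cube $J\mapsto(R_J)_0$. Put $k=j(I)$. The ring $R_J$ depends only on $j(J)$. So this total fiber is zero if the cube has a direction greater than $k$. Otherwise it is the fiber of $(R_I)_0\to R_I[x_k^{-1}]_0$. In either case $T'$ is concentrated in cohomological degree $2$, and a preimage exists. At $I=\varnothing$ we obtain a lift of $\cH_N$.

Finally, $\cH_N$ is a restriction of $\cS_N$, and $\Def(\cS_N)\simeq\Def(\cH_N)$ by Lemma~\ref{lem:morita}. The map $\bigoplus_\mu R^\mu\to R$ on endomorphisms of the unit is a projection. So the fiber of $T(\cS_N)\to T(\cH_N)$ is concentrated in cohomological degree $1$. By Lemma~\ref{lem:criterion}, our lift extends to $\cS_N$.
\end{proof}

From now on we fix a lift $\mathbf S_N$ of $\cS_N$ for each $N$.

\section{Spectral 2-representations}\label{sec:reps}

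\subsection{Highest weight 2-representations}

\begin{definition}
Let $\lambda\in\Z^n$ be dominant. Take the quotient of the 2-representation $\cU\one_\lambda$ by the invariant ideal generated by the objects $E_i\one_\lambda$ and the endomorphisms of $\one_\lambda$ of positive degree. Let $\cV(\lambda)$ be its idempotent completion.
\end{definition}

The weight categories of $\cV(\lambda)$ are the categories of finitely generated graded projective modules over cyclotomic KLR algebras \cite{KK,Web2}. Below we use only the definition.

\begin{proposition}\label{prop:rep}
Let $\lambda$ be dominant with nonnegative entries and sum $N$. There is a lift of $\cV(\lambda)$ that carries an action of the sub-2-category of $\mathbf S_N$ generated by the image of $\Phi$ on 1-morphisms. On homotopy categories this gives the action of $\cU$.
\end{proposition}

\begin{proof}
Pad $\lambda$ with zeros, and let $I$ be the set of objects $\mu>\lambda$ of $\cS_N$. Let $\overline{\mathbf D}$ be the Verdier quotient of $D(\mathbf S_N)$ by the ideal generated by the $\one_\mu$ with $\mu\in I$. Let $\mathbf E$ be the graded $E_2$-ring $\End_{\overline{\mathbf D}}(\one_\lambda)$. It is connective, because the ideal is generated by objects of $\mathbf S_N$.

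We claim that $\mathbf E$ vanishes in negative degrees and is $\Sph$ in degree zero. This can be checked after tensoring with $\Z$, and it is clear if $I$ is empty. Otherwise, take the triangle $M\to\one\to Q$ of Proposition~\ref{prop:approx}. The object $M^\flat$ lies in the ideal, by \eqref{eq:coend}. The object $Q^\flat$ is right orthogonal to the ideal, by Lemma~\ref{lem:generate}. Hence
\[
\mathbf E\otimes\Z\simeq Q\la\lambda\ra\{-\ell_\lambda\}.
\]
Since $\lambda$ is dominant, each $\mu=\lambda+\beta\in I$ satisfies
\[
\ell_\mu-\ell_\lambda=(\lambda,\beta)+\tfrac12\|\beta\|^2>0 .
\]
So $M\la\lambda\ra$ lies in degrees greater than $\ell_\lambda$, and $\mathbf E\otimes\Z$ agrees with $R^\lambda$ in degrees $\le0$. This proves the claim. Projection to degree zero is therefore a map of $E_2$-rings $\mathbf E\to\Sph$.

By (U3) and Lemma~\ref{lem:reduction}, every 1-morphism $\lambda\to\lambda$ of $\mathbf S_N$ becomes, in $\overline{\mathbf D}$, a summand of a finite sum of shifts of $\one_\lambda$. So the endomorphism category of $\lambda$ in $\overline{\mathbf D}$ is the monoidal category of graded $\mathbf E$-modules. Form
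\[
\overline{\mathbf D}\one_\lambda\otimes_{\operatorname{Mod}(\mathbf E)}\operatorname{Mod}(\Sph),
\]
using graded modules. This is a left $\mathbf S_N$-module. Let $v$ be the image of $\one_\lambda$. For 1-morphisms $x,y$ with source $\lambda$,
\[
\Hom(xv,yv)\simeq\Hom_{\overline{\mathbf D}}(\one_\lambda,x^\vee y)\otimes_{\mathbf E}\Sph .
\]
This is a summand of a finite sum of grading shifts of $\Sph$, and hence a finite wedge of spheres.

Let $\mathbf V$ be the graded category generated by the objects $\Phi(x)v$. We have $E_iv=0$ and $\End(v)=\Sph$. So $x\mapsto\Phi(x)v$ defines a map of 2-representations from $\cV(\lambda)$ to the homotopy category of $\mathbf V$. By adjunction and Lemma~\ref{lem:reduction}, it is fully faithful if it is bijective on $\End(\one_\lambda)$. That ring is a quotient of $\Z$ in $\cV(\lambda)$, by (U1), and it maps onto $\pi_0\End(v)=\Z$. So the map is an equivalence.
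\end{proof}

\subsection{The limit of many variables}

The 2-category $\cU$ is a disjoint union of pieces indexed by the sum of the entries of a weight. Fix one piece, with sum $N_0$. For large $m$, let $\Phi_m\colon\cU\to\cS_{N_0+nm}$ be the 2-functor that adds $(m,\dots,m)$ to all weights and then applies $\Phi$.

\begin{lemma}\label{lem:stable}
For fixed 1-morphisms $a,b$ and a fixed degree $d$, the 2-functor $\Phi_m$ is bijective on $\Hom(a,b)_d$ for all large $m$.
\end{lemma}

\begin{proof}
By adjunction, it is enough to treat the groups
\[
H(x)=\Hom(\one_\mu,x)\{\|\mu\|^2/2\}
\]
for words $x\colon\mu\to\mu$. As in \eqref{eq:rotate}, the adjunctions of $\cU$ give isomorphisms $H(ab)\cong H(ba)$ of degree zero. These commute with $\Phi_m$.

Surjectivity holds for every $m$; over a field this is the fullness theorem of \cite{Web1}. It holds for empty words by (U2). It follows in general from Lemma~\ref{lem:reduction}, by descending induction on the finitely many weights that $\Phi_m$ does not kill and induction on the length.

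For injectivity, use induction on the length $L$ of $x$. The case $L=0$ follows from (U1) and (U2). Let $L>0$ and apply Lemma~\ref{lem:reduction} $r$ times, replacing $ab$ by $ba$ after each application. Compatibly with $\Phi_m$, this exhibits $H(x)$ as a summand of the sum of a group $H(x_r)$ and finitely many shifts of groups attached to shorter words.

Here $x_r$ is a word of length $L$ at a weight $\mu_r$, and $\mu<\mu_1<\mu_2<\cdots$. So $\|\mu_r\|\to\infty$. By (U1), $H(x_r)$ vanishes below degree
\[
\tfrac12\|\mu_r\|^2-C_L(1+\|\mu_r\|).
\]
In any fixed degree it is therefore zero for large $r$, and the inductive hypothesis applies to the remaining terms.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Let $\mathbf S^{(m)}$ be the 2-category with the same objects as our piece of $\cU$, whose morphism categories are the full subcategories of $\mathbf S_{N_0+nm}$ generated by the image of $\Phi_m$. Choose a nonprincipal ultrafilter $\mathfrak u$ on the natural numbers. Form the ultraproduct
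\[
\mathbf S^*=\operatorname*{colim}_{Y\in\mathfrak u}\ \prod_{m\in Y}\mathbf S^{(m)},
\]
one morphism category at a time. Ultraproducts commute with finite products, with passage to the homotopy category $h$, and with homotopy groups of mapping spaces. So $\mathbf S^*$ is a graded 2-category, and the $\Phi_m$ define a 2-functor $\cU\to h\mathbf S^*$. Define
\[
\mathbf U=\cU\times_{h\mathbf S^*}\mathbf S^* ,
\]
again one morphism category at a time. Its homotopy 2-category is $\cU$.

Fix $a,b,d$ and put $A=\Hom_{\cU}(a,b)_d$. By Lemma~\ref{lem:stable}, this is a finitely generated free abelian group. For $i>0$, the group $\pi_i\Hom_{\mathbf U}(a,b)_d$ is the ultraproduct of groups that equal $A\otimes\pi_i\Sph$ for all large $m$. Since $\pi_i\Sph$ is finite, this ultraproduct is $A\otimes\pi_i\Sph$. So a basis of $A$ gives an equivalence from a finite wedge of spheres to $\Hom_{\mathbf U}(a,b)_d$. Taking the union over $N_0$ proves Theorem~\ref{thm:A}.

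Now let $\lambda$ be dominant with sum $N_0$. For large $m$, Proposition~\ref{prop:rep} applies to $\lambda+(m,\dots,m)$. It gives a 2-representation $\mathbf V^{(m)}$ of $\mathbf S^{(m)}$ whose homotopy category is $\cV(\lambda)$ as a 2-representation of $\cU$. The ultraproduct $\mathbf V^*$ is a 2-representation of $\mathbf S^*$. Hence
\[
\mathbf V(\lambda)=\cV(\lambda)\times_{h\mathbf V^*}\mathbf V^*
\]
is a 2-representation of $\mathbf U$. The same computation of homotopy groups shows that it is a lift of $\cV(\lambda)$.

The endomorphism ring of the sum of the objects $F_{i_1}\cdots F_{i_r}v$ of a given weight is then a lift of the corresponding cyclotomic KLR algebra. This proves Theorem~\ref{thm:B}.
\end{proof}

\end{document}
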